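\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\renewcommand{\theenumi}{\roman{enumi}}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\norm}[1]{\Vert #1 \Vert}
\newcommand{\ang}[1]{\langle #1 \rangle}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sbb}{\mathsf{b}}
\newcommand{\scc}{\mathsf{c}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Dir}{\mathcal{D}}
\newcommand{\Hul}{H^{s}_{\mathrm{ul}}}
\newcommand{\la}{\lessapprox}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

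\title{On the Newtonian limit of the Einstein-Dirac system\\ with large gravitational waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a Dirac spinor coupled to its own gravitational field through the Einstein equations, and let the speed of light $c$ tend to infinity. For smooth spinor data of any size, and without symmetry, we prove that the solutions exist on any given interval of Newtonian time and converge to solutions of the Schr\"odinger-Newton system. For the Cauchy problem this limit had only been derived formally.

The data may contain gravitational waves of amplitude $c^{-1/2-\sigma}$, for any $\sigma>0$. This is far above the size $c^{-2}$ of the Newtonian field. We also prove that the exponent $1/2$ is optimal: a wave of amplitude $c^{-1/2}$ leaves on the spinor a phase, which we compute, and which changes the limiting motion.

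The main tool is the gain of $c^{-1/2}$ in spacetime estimates for the product of a fast wave and a slow matter field, which Bechouche, Mauser and Selberg exploited for the Dirac-Maxwell system.
\end{abstract}

\section{Introduction}

This paper concerns the Einstein-Dirac (abbr.\ \emph{ED}) system for large values of the speed of light $c$. Put $\e=1/c$ and choose units in which $\hbar$, the mass of the spinor and $4\pi G$ equal one. The system then reads
\begin{equation}\label{ED}
  R_{ab}-\tfrac12R\,\eta_{ab}=2\e^2T_{ab},\qquad i\e\gamma^a\nabla_a\psi=\psi,
\end{equation}
where
\begin{equation}\label{Tdef}
  T_{ab}=-\tfrac12\re\ang{\alpha_a\Psi_b+\alpha_b\Psi_a,\psi},\qquad \Psi_b=i\e\nabla_b\psi .
\end{equation}
One seeks a Lorentzian metric $g$ and a spinor $\psi(t,x)\in\C^4$ on a slab in $\R^{1+3}$ with spacelike slices $t=\text{const}$. The coordinate $t$ is a length, and the Newtonian time is
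$$\tau=\e t .$$
The spinor and the indices $a,b,c\in\{0,1,2,3\}$ refer to the orthonormal frame in which $e_0$ is the future unit normal of the slices and $e_1,e_2,e_3$ are obtained from $\partial_1,\partial_2,\partial_3$ by the Gram-Schmidt process. These indices are moved with $\eta=\mathrm{diag}(-1,1,1,1)$. Greek indices refer to coordinates, and $j,k,l$ run over $1,2,3$. The lapse is $N=(-g^{-1}(dt,dt))^{-1/2}$, and $\ang{\cdot,\cdot}$ is the inner product of $\C^4$. In terms of the Pauli matrices $\sigma^j$,
$$
  \beta=\begin{pmatrix}I&0\\0&-I\end{pmatrix},\qquad \alpha^0=I,\qquad
  \alpha^j=\begin{pmatrix}0&\sigma^j\\ \sigma^j&0\end{pmatrix},\qquad \gamma^a=\beta\alpha^a,
$$
so $\gamma^a\gamma^b+\gamma^b\gamma^a=-2\eta^{ab}$. The spin connection is $\nabla_a\psi=e_a(\psi)+\Omega_a\psi$, with $\Omega_a=\frac14g(\nabla_ae_b,e_c)\gamma^b\gamma^c$. The Dirac equation is equivalent to
\begin{equation}\label{Psi0}
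  \Psi_0=\beta\psi-\alpha^j\Psi_j,
\end{equation}
and it implies that $-\eta^{ab}T_{ab}$ equals the scalar
$$\rho=\ang{\beta\psi,\psi}.$$

The Cauchy data are a Riemannian metric $q$ on $\R^3$, a second fundamental form $K$ and a spinor $\psi_0$. They determine $\Psi_j$, and then $\Psi_0$ by \eqref{Psi0}. We take the initial slice to be maximal, so that the constraints are
\begin{equation}\label{Constraints}
  \tr_qK=0,\qquad R(q)-|K|_q^2=4\e^2T_{00},\qquad (\dv_qK)_j=-2\e^2T_{0j}.
\end{equation}
With $q_E$ the Euclidean metric, we measure $(q-q_E,K)$ in the unweighted norms
$$\norm{(p,K)}_s=\norm{p}_{L^6}+\norm{\nabla p}_{H^s}+\norm{K}_{H^s}.$$

The expected limit is the Schr\"odinger-Newton (abbr.\ \emph{SN}) system
\begin{equation}\label{SN}
  i\partial_\tau v=\beta\left(-\tfrac12\Delta+U\right)v,\qquad
  U=U[v]:=\Delta^{-1}\bigl(|v_+|^2-|v_-|^2\bigr),
\end{equation}
where $v_+,v_-$ are the upper and lower 2-spinors of $v$. For $v_-=0$ this is the equation proposed by Di\'osi and Penrose \cite{Di,Pe}. The system is globally well posed; see Lemma \ref{SNLemma}.

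We have two results. The first justifies the passage from \eqref{ED} to \eqref{SN}. The second identifies the amplitude of gravitational waves at which the limit changes.

\subsection{Newtonian limit}

Giulini and Gro{\ss}ardt \cite{GG} obtained \emph{SN} from \emph{ED} by a formal expansion in $1/c$ for spherically symmetric metrics; see also the formal derivation in \cite{KPDS}. The closest rigorous results are those of Stuart \cite{St} and Rota Nodari \cite{RN}. They construct static, spherically symmetric states of the type found numerically in \cite{FSY}, by perturbing the ground state of \emph{SN}. For time-dependent solutions we know of no proof of convergence, nor of existence on an interval of Newtonian time independent of $c$.

For classical matter the Newtonian limit was established by Rendall \cite{Re} (Vlasov matter) and by Oliynyk \cite{Ol1,Ol2} (perfect fluids). Among these, \cite{Ol2} admits the most radiation, namely waves of amplitude $O(\e^2)$ in weighted spaces. The linear Klein-Gordon equation on a prescribed metric is treated in \cite{HJSV}. For the Dirac-Maxwell system the limit is due to Bechouche, Mauser and Selberg \cite{BMS} and to Masmoudi and Nakanishi \cite{MN}.

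Throughout, $(q^\e,K^\e,\psi_0^\e)$ is a family of solutions of \eqref{Constraints} with all the norms $\norm{(q^\e-q_E,K^\e)}_s$ and $\norm{\psi_0^\e}_{H^s}$ finite, and
\begin{equation}\label{SpinorData}
  \norm{\psi_0^\e}_{H^s}=O(1)\ \text{ for every } s,\qquad \psi_0^\e\to v_0\ \text{ in } L^2,\qquad\text{as }\e\to0 .
\end{equation}
By interpolation, the convergence holds in every $H^k$. We fix $0<\sigma\le1/2$.

\begin{theorem}\label{Thm1}\textbf{(Newtonian limit of ED.)}
Assume \eqref{SpinorData} and
\begin{equation}\label{Sub}
  \norm{(q^\e-q_E,K^\e)}_s=O(\e^{1/2+\sigma})\quad\text{for every } s .
\end{equation}
Let $v$ solve \eqref{SN} with $v(0)=v_0$, and let $0<T<\infty$. For all sufficiently small $\e$ there is a smooth solution $(g^\e,\psi^\e)$ of \eqref{ED} on $[0,T/\e]\times\R^3$ with the given data, such that:
\begin{enumerate}
\item $g^\e-\eta=O(\e^{1/2})$ uniformly on the slab.
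\item For every integer $k\ge1$ and every $\sigma'<\sigma$,
$$
  \sup_{0\le t\le T/\e}\norm{\psi^\e(t)-e^{-i\beta t/\e}v(\e t)}_{H^k}
  =O\bigl(\e^{\sigma'}+\norm{\psi_0^\e-v_0}_{H^k}\bigr).
$$
\item As a function of $(\tau,x)$, $\e^{-2}(N^\e-1)\to U[v]$ in $L^2([0,T];L^\infty)$.
\end{enumerate}
\end{theorem}

In the Hamiltonian constraint, the energy of the waves is quadratic in their amplitude, while the rest energy of the spinor is of size $\e^2$. Thus \eqref{Sub} allows the waves to outweigh the matter by a factor $c^{1-2\sigma}$.

\subsection{The borderline amplitude}

A symmetric tensor on $\R^3$ is called \emph{TT} if its Euclidean trace and divergence vanish. Nonzero TT tensors in $C_c^\infty$ exist: take the linearized Cotton-York tensor of a compactly supported perturbation of $q_E$ (see \cite{Be}). Given TT tensors $\tilde q,\tilde K\in C_c^\infty$, let $\ell$ be the linear gravitational wave
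\begin{equation}\label{ell}
  \ell_{0\mu}=0,\qquad(\partial_t^2-\Delta)\ell_{jk}=0,\qquad(\ell_{jk},\partial_t\ell_{jk})\vert_{t=0}=(\tilde q_{jk},-2\tilde K_{jk}),
\end{equation}
and set
\begin{equation}\label{Phi}
  \omega=\frac14\int_0^\infty\sum_{j,k}(\partial_t\ell_{jk})^2\,dt,\qquad
  \Phi(x)=-\frac1{4\pi}\int\Bigl(\frac1{|x-y|}-\frac1{|y|}\Bigr)\omega(y)\,dy .
\end{equation}
By Huygens' principle $\omega(y)=O(|y|^{-2})$. Hence $\Phi$ is well defined, and $\Delta\Phi=\omega$.

\begin{theorem}\label{Thm2}\textbf{(Limit at the borderline amplitude.)}
Assume \eqref{SpinorData} and
\begin{equation}\label{Crit}
  \norm{(q^\e-q_E,K^\e)-\e^{1/2}(\tilde q,\tilde K)}_s=O(\e^{1/2+\sigma})\quad\text{for every } s .
\end{equation}
Then the existence statement and part (i) of Theorem \ref{Thm1} remain true. Moreover, there are real numbers $\theta_\e=O(\log\frac1\e)$ such that, for every $k$,
$$
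  \sup_{1\le t\le T/\e}\norm{\psi^\e(t)-e^{-i\beta(t/\e+\theta_\e)}v(\e t)}_{H^k}\longrightarrow0,
$$
where $v$ solves \eqref{SN} with the modified datum $v(0)=e^{-i\beta\Phi}v_0$.
\end{theorem}

The wave leaves the matter in a Newtonian time $O(\e)$. Meanwhile its effective energy, in the sense of Isaacson \cite{Is}, attracts the matter and changes its velocity by $-\nabla\Phi$.

The constraints leave the spinor and the waves free, as we prove in Sect.\ \ref{DataSection}:

\begin{proposition}\label{DataProp}
Let $\psi_0^\e$ be bounded in every $H^s$, and let $p^\e,P^\e$ be TT tensors with $\e^{-1/2}\norm{(p^\e,P^\e)}_s$ bounded for every $s$. For small $\e$ there are smooth solutions $(q^\e,K^\e,\psi_0^\e)$ of \eqref{Constraints} such that, for every $s\ge3$,
$$\norm{(q^\e-q_E-p^\e,K^\e-P^\e)}_s=O\bigl(\norm{(p^\e,P^\e)}_s^2+\e^2\bigr).$$
\end{proposition}

\begin{corollary}\label{Sharp}\textbf{(Sharpness.)}
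There is a datum $v_0$ with the following property. Under \eqref{Sub}, the supremum of $\rho^\e$ over the slab tends to $\norm{v_0}_{L^\infty}^2$. For a suitable family satisfying \eqref{Sub} with $\sigma=0$, its lower limit is strictly larger.
\end{corollary}

\begin{proof}
Take $v_0=(\varphi,0,0,0)$, where $\varphi$ is the positive, radially decreasing ground state of the Choquard equation \cite{Li}. The solution of \eqref{SN} with this datum is a standing wave, which gives the first claim. Now apply Proposition \ref{DataProp} to $\e^{1/2}(\tilde q,\tilde K)$ with $\tilde K(0)\neq0$, so that $\omega(0)>0$. The limit in Theorem \ref{Thm2} has $v_-=0$ and
$$\partial_\tau|v|^2(0,0)=\dv(\varphi^2\nabla\Phi)(0)=\varphi(0)^2\omega(0)>0 .$$
Thus $|v(\tau,0)|>\varphi(0)$ for small $\tau>0$.
\end{proof}

\begin{remark}
Since $\rho$ is a scalar, this discrepancy is not an effect of the coordinates or of the frame. We do not treat amplitudes which are $o(\e^{1/2})$ but violate \eqref{Sub} for all $\sigma>0$, and we make no attempt to minimize the regularity of the data.
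\end{remark}

\subsection{Method}

From \cite{BMS} we take the following idea. A wave of speed $c$ meets slow matter only briefly, so their product gains a factor $\e^{1/2}$ in $L^2$ of space and Newtonian time, and this gain pays for a large field. We also follow \cite{BMS} in using the spectral projections of the free Dirac operator, in integrating a singular source by parts in time, and in relying on the charge rather than the indefinite energy.

The Fourier methods of \cite{BMS} are not directly available for a quasilinear system. We obtain the gain in physical space, by pairing local energy decay (cf.\ \cite{KSS}) with a maximal function, in the manner of \cite{KPV}. There are two further difficulties.

First, the Dirac equation contains the potential $\e^{-1}(N-1)$, which acts for a time $T/\e$. So the lapse must be known with precision $o(\e^2)$, although the metric oscillates with amplitude up to $\e^{1/2}$. Harmonic time is unsuitable for this. We construct a better time function by solving an eikonal equation approximately, again with the help of local energy decay. The phase $\Phi$ appears in this step.

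Second, $T_{ab}$ contains $\nabla_a\psi$, and the harmonic reduction seems to lose a derivative. In \cite{BMS} the Dirac equation is squared and the resulting terms are improved by the gauge condition. Similarly, we differentiate it covariantly, which produces only Ricci curvature. Derivatives of the spinor are used as unknowns for the same reason by Zhao and Wu \cite{ZW}, in the characteristic problem at fixed $c$.

Sect.\ \ref{Prelim} contains the reduction to a hyperbolic system. The spacetime estimates are stated in Sect.\ \ref{Spacetime} and proved in Sect.\ \ref{SpacetimeProofs}. In Sect.\ \ref{Radiation} we construct the radiation field and the time function. The coupled system is estimated in Sect.\ \ref{Main}, and the theorems are deduced in Sect.\ \ref{Limit}. We use the following conventions.
\begin{itemize}
\item We assume \eqref{Crit}, of which \eqref{Sub} is the case $\ell=0$. We drop the superscript $\e$, take $\e$ small, and put
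$$L=T/\e,\qquad\delta=\e^{1/2+\sigma},\qquad\Lambda(t)=\e^{1/2}\ang{t}^{-1/2},$$
where $\ang{t}=(1+|t|^2)^{1/2}$.
\item Constants in $\lesssim$ may depend on $T$, $\sigma$, the number of derivatives and the bounds on the data, but not on $\e$. Thus $\e\le\delta$, $L^{1/2}\delta\lesssim\e^\sigma$ and $\int_0^{L+2}\Lambda\lesssim1$.
\item $A\la B$ means that $A\le C_\zeta\e^{-\zeta}B$ for every $\zeta>0$.
\item Without an index, $\nabla$ is the spatial gradient and $\partial$ the spacetime gradient. Multi-indices are denoted by $I$. In $L^pX$ the first norm is in time. $\Delta^{-1}$ is convolution with $-1/(4\pi|x|)$.
\end{itemize}

\section{Preliminaries}\label{Prelim}

Let $(x^0,x)$ be coordinates with $\{x^0=0\}=\{t=0\}$; they will turn out to be harmonic. Write $D_\mu=\partial/\partial x^\mu$, and regard $\Gamma_\mu=g^{\kappa\lambda}(D_\kappa g_{\lambda\mu}-\frac12D_\mu g_{\kappa\lambda})$ as a one-form. Then (see \cite[Ch.\ 14]{Ri})
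\begin{equation}\label{Ricci}
  2R_{\mu\nu}-\nabla_\mu\Gamma_\nu-\nabla_\nu\Gamma_\mu=-g^{\kappa\lambda}D_\kappa D_\lambda g_{\mu\nu}+F_{\mu\nu}(g)(Dg,Dg),
\end{equation}
where $F(g)$ is a quadratic form depending smoothly on $g$. For a metric $-(dx^0)^2+q$ with $K=-\frac12D_0q$, one has $R_{00}=D_0\tr_qK-|K|_q^2$ and $\nabla_0\Gamma_0=D_0\tr_qK$. Hence
\begin{equation}\label{F00}
  F_{00}(\eta)(D\ell,D\ell)=-\tfrac12\sum\nolimits_{j,k}(D_0\ell_{jk})^2\qquad\text{whenever }\ell_{0\mu}\equiv0 .
\end{equation}

Put $\Dir=\gamma^a\nabla_a$. We need the standard identities (see \cite{Fr}; their proofs do not depend on the signature)
\begin{equation}\label{Lich}
  \gamma^a\nabla_a\nabla_b\psi=\nabla_b\Dir\psi+\tfrac12R_{bc}\gamma^c\psi,\qquad
  \Dir^2=-\nabla^a\nabla_a+\tfrac14R .
\end{equation}
We now treat the spinor-valued one-form $\Psi$ as an independent unknown. Define $T_{ab}$ by the first formula in \eqref{Tdef}, and $M_{ab}=2\e^2(T_{ab}-\frac12\eta_{ab}T^c{}_c)$. The \emph{reduced system} is
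\begin{subequations}\label{Red}
\begin{align}
  g^{\kappa\lambda}D_\kappa D_\lambda g_{\mu\nu}&=F_{\mu\nu}(g)(Dg,Dg)-2M_{\mu\nu},\label{RedA}\\
  (\Dir+i/\e)\psi&=-\tfrac14\Gamma_a\gamma^a\psi,\label{RedB}\\
  (\Dir+i/\e)\Psi_b&=\tfrac{i\e}2M_{bc}\gamma^c\psi .\label{RedC}
\end{align}
\end{subequations}
The initial values of $\psi,\Psi$ are those determined by the Cauchy data, and at $x^0=0$
\begin{equation}\label{GaugeData}
\begin{gathered}
  g_{00}=-1,\quad g_{0j}=0,\quad g_{jk}=q_{jk},\quad D_0g_{jk}=-2K_{jk},\\
  D_0g_{00}=0,\quad D_0g_{0j}=q^{kl}(\partial_kq_{lj}-\tfrac12\partial_jq_{kl}).
\end{gathered}
\end{equation}
Since $\tr_qK=0$, this gives $\Gamma=0$ initially. The r.h.s.\ of \eqref{RedB} is chosen so that no derivative is lost in the next proof.

\begin{lemma}\label{RedLemma}
A smooth solution of \eqref{Red} with these data, on a slab where $g$ is uniformly close to $\eta$, satisfies $\Gamma=0$ and $\Psi_b=i\e\nabla_b\psi$. Hence it solves \eqref{ED}.
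\end{lemma}

\begin{proof}
Let $\mathcal L(\dots)$ denote real-linear expressions with smooth coefficients. Set
$$C_b=\Psi_b-i\e(\nabla_b\psi-\tfrac14\Gamma_b\psi).$$
By \eqref{Lich} and \eqref{RedB},
$$
  (\Dir+i/\e)(\nabla_b\psi-\tfrac14\Gamma_b\psi)
  =\tfrac14\bigl(2R_{bc}-\nabla_b\Gamma_c-\nabla_c\Gamma_b\bigr)\gamma^c\psi+\mathcal L(\Gamma).
$$
The bracket on the right equals $2M_{bc}$, by \eqref{Ricci} and \eqref{RedA}. Therefore
\begin{equation}\label{Ceq}
  (\Dir+i/\e)C_b=\mathcal L(\Gamma).
\end{equation}

Let $T_{ab}[\psi]$ be the tensor obtained by putting $i\e\nabla_b\psi$ in place of $\Psi_b$, and let $\Xi=(i\Dir-\e^{-1})\psi=\mathcal L(\Gamma)$. The Hermitian form $(\phi,\psi)=\ang{\beta\phi,\psi}$ is parallel, and the $\gamma^a$ are symmetric for it. In particular, $(i\gamma^a\phi,\phi)$ is imaginary for every $\phi$. Using both identities in \eqref{Lich}, we get
$$
  -\tfrac2\e\nabla^aT_{ab}[\psi]=\re\bigl\{(\nabla_b\Xi,\psi)-(\nabla_b\psi,\Xi)+(i\gamma_b(i\Dir+\e^{-1})\Xi,\psi)\bigr\}.
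$$
As $T_{ab}-T_{ab}[\psi]=\mathcal L(\Gamma,C)$, the contracted Bianchi identity yields
\begin{equation}\label{Gammaeq}
  \nabla^a\nabla_a\Gamma_b=\mathcal L(\Gamma,\partial\Gamma,C,\partial C).
\end{equation}
Initially $\Gamma=0$, so \eqref{RedB} is the Dirac equation there, and $C=0$ by \eqref{Psi0}. The constraints say that the normal components of $\nabla_a\Gamma_b+\nabla_b\Gamma_a-\eta_{ab}\nabla^c\Gamma_c$ vanish initially, so $\partial\Gamma=0$ there as well. Finally, \eqref{Gammaeq}, \eqref{Ceq} and the spatial derivatives of \eqref{Ceq} form a linear homogeneous symmetric hyperbolic system for $(\Gamma,\partial\Gamma,C,\partial_xC)$. Its data vanish, hence so does its solution.
\end{proof}

For local existence we use the classical theorem on quasilinear symmetric hyperbolic systems in $\R^3$ (\cite{Ka}, \cite[Ch.\ 2]{Ma}). Suppose that the coefficients are smooth, with bounded derivatives when the unknown ranges over a compact set, and that the data and the inhomogeneous term lie in every $H^s$. Then there is a unique local solution lying in every $H^s$. It continues as long as its $H^3$ norm is bounded and its values stay in a compact subset of the region of hyperbolicity.

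We next record what we need about the limit system.

\begin{lemma}\label{SNLemma}
Let $k\ge1$. The system \eqref{SN} is globally well posed in $H^k$, and its solution map into $C([0,T];H^k)$ is bounded and Lipschitz on bounded sets. Moreover,
\begin{equation}\label{L2Lip}
  \norm{U[u]u-U[v]v}_{L^2}\lesssim(\norm{u}_{H^1}+\norm{v}_{H^1})^2\norm{u-v}_{L^2}.
\end{equation}
\end{lemma}

\begin{proof}
Hardy's inequality gives $\norm{\Delta^{-1}(uv)}_{L^\infty}\lesssim\norm{\nabla u}_{L^2}\norm{v}_{L^2}$, whence \eqref{L2Lip}. We also have $\norm{U[v]}_{L^\infty}\lesssim\norm{v}_{L^2}\norm{v}_{L^6}$, and $\norm{\nabla^kU[v]}_{L^6}\lesssim\norm{v}_{L^3}\norm{v}_{H^k}$ since $\Delta^{-1}:L^{6/5}\to L^6$. By the product rule,
$$\norm{U[v]v}_{H^k}\lesssim\norm{v}_{L^2}\norm{v}_{L^6}\norm{v}_{H^k}\qquad(k\ge0).$$
In the same way the nonlinearity is Lipschitz on bounded sets of $H^k$, $k\ge1$, so local solutions exist. They conserve $m=\norm{v}_{L^2}$. On an interval of length $d$, the endpoint Strichartz estimate \cite{KT} gives
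$$\norm{v}_{L^2L^6}\lesssim m+d^{1/2}m^2\norm{v}_{L^2L^6}.$$
So $\norm{v}_{L^2L^6}\lesssim m$ on intervals whose length depends only on $m$. Gronwall's inequality finishes the proof.
\end{proof}

Finally, let $Q=\beta-i\e\alpha^j\partial_j$, so that $Q^2=1-\e^2\Delta$. Its symbol has the eigenvalues $\pm\ang{\e\xi}$, with projections $\frac12(I\pm\beta)+O(\e|\xi|)$, as in \cite{BMS}. Put $V(\tau)=e^{i\beta\tau\Delta/2}$. Since $\ang{\e\xi}=1+\frac12\e^2|\xi|^2+O(\e^4|\xi|^4)$,
\begin{equation}\label{Propagator}
  \norm{e^{-itQ/\e}\phi-e^{-i\beta t/\e}V(\e t)\phi}_{L^2}\lesssim\e\norm{\phi}_{H^4}\qquad\text{for }|t|\le L .
\end{equation}

\section{Spacetime estimates}\label{Spacetime}

Here all spacetime norms are taken over $[0,L']\times\R^3$, with $L'\le L+2$. The proofs are in Sect.\ \ref{SpacetimeProofs}. Define
$$
  \norm{w}_{\mathcal S}=\norm{w}_{L^\infty_{t,x}}+\norm{w}_{L^2L^\infty},\qquad
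  \norm{w}_{LE}=\sup_{y\in\R^3,\ r\ge1}r^{-1/2}\norm{w}_{L^2([0,L']\times B(y,r))} .
$$

\begin{lemma}\label{Linear}
Suppose $\partial_tu=w+X$ and $\partial_tw=\Delta u+Y$, with $u(t),X(t)\in L^6$. Then
$$
  \norm{u}_{\mathcal S}+\norm{\nabla\Delta^{-1}w}_{\mathcal S}+\norm{(\nabla u,w)}_{LE}
  \la\norm{(\nabla u,w)(0)}_{H^1}+\norm{(\nabla X,Y)}_{L^1H^1}.
$$
\end{lemma}

The next lemma plays the role of the bilinear estimates of \cite{BMS}. In part (i), $w$ is fast and $n$ is slow. H\"older's inequality in time would cost $L^{1/2}\sim\e^{-1/2}$, and that factor is absent.

\begin{lemma}\label{Bilinear}
We have:
\begin{enumerate}
\item $\norm{w\,\Delta^{-1}n}_{L^2_{t,x}}\lesssim(\norm{w}_{\mathcal S}+\norm{w}_{LE})\bigl(\norm{n(0)}_{L^1}+\norm{\partial_tn}_{L^1_{t,x}}\bigr)$.
\item Uniformly in $x$,
$$\iint\frac{|uw|(t,y)}{|x-y|^2}\,dy\,dt\la\bigl(\norm{u}_{\mathcal S}+\norm{u}_{L^\infty L^6}\bigr)\bigl(\norm{w}_{\mathcal S}+\norm{w}_{LE}+\norm{w}_{L^\infty L^2}\bigr).$$
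\item Fix $r_0>0$ and let $\Sigma_t=\{x:\bigl||x|-t\bigr|\le r_0\}$. For $u\in L^6(\R^3)$,
$$\e^{1/2}\ang{t}^{-1}\norm{u}_{L^2(\Sigma_t)}\lesssim\Lambda(t)\norm{\nabla u}_{L^2}.$$
\end{enumerate}
\end{lemma}

Part (iii) will be used together with the following consequence of Kirchhoff's formula, valid for large $r_0$:
\begin{equation}\label{Huygens}
  |\partial^I\ell(t,\cdot)|\lesssim\ang{t}^{-1}\mathbf 1_{\Sigma_t}.
\end{equation}

Coefficients will be measured in Kato's space $\Hul$, normed by the supremum of the $H^s$ norms over unit balls. Let $s\ge3$. The usual Sobolev product rules, applied on unit balls, show that $\Hul$ is an algebra stable under smooth functions, and that for $|I|\le m\le s$,
\begin{equation}\label{ul}
  \norm{au}_{H^m}+\norm{[\partial_x^I,a]\nabla u}_{L^2}\lesssim\norm{a}_{\Hul}\norm{u}_{H^m}.
\end{equation}
Also, $\norm{a}_{\Hul}\lesssim\norm{\nabla a}_{H^{s-1}}$ if $a\in L^6$.

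The last lemma is an energy inequality for a source which is not small but varies slowly. The device is familiar from singular limits, see e.g.\ \cite{SW}.

\begin{lemma}\label{Energy}
Let $s\ge3$ and $1\le m\le s$. Suppose $(\partial_t^2-\Delta-a^{\mu j}\partial_\mu\partial_j)u=n+Y$, with zero data and real coefficients. If $\norm{a}_{L^\infty_{t,x}}+\norm{a}_{L^1\Hul}+\norm{\partial_ta}_{L^1L^\infty}$ is sufficiently small, then
$$
  \norm{\partial u}_{L^\infty H^m}\lesssim\norm{Y}_{L^1H^m}+\norm{n}_{L^\infty(H^{m-1}\cap L^1)}+\norm{\partial_tn}_{L^1(H^{m-1}\cap L^1)} .
$$
\end{lemma}

\section{The radiation field and the time function}\label{Radiation}

In the first two subsections we work in the coordinates $(x^0,x)$, on $0\le x^0\le L+2$. There $x^0$ is the time variable in $\partial$, $\nabla$, $\ell$, $\Lambda$ and all norms.

\begin{definition}
We write $u=\cO(A)$ if $\norm{\partial^Iu}_{\mathcal S}\la A$ for every spacetime multi-index $I$.
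\end{definition}

\subsection{Estimates for the radiation field}

Let $\bar g=\eta+h$ solve \eqref{RedA} with $M=0$ and with the data \eqref{GaugeData}. It is only an auxiliary metric and need not be Ricci flat. Its equation can be written
\begin{equation}\label{heq}
  (\partial_0^2-\Delta)h=\mathcal N(h):=a^{\mu j}(h)\partial_\mu\partial_jh+(\bar g^{00})^{-1}F(\bar g)(\partial h,\partial h),
\end{equation}
with $a^{\mu j}$ smooth and $a^{\mu j}(0)=0$. Put $h'=h-\e^{1/2}\ell$.

\begin{proposition}\label{hProp}
The solution exists for $0\le x^0\le L+2$. We have $h'=\cO(\delta)$ and, for all $I$,
\begin{equation}\label{hBounds}
  \norm{\partial^I\partial h'}_{L^\infty L^2}+\norm{\partial^I\partial h'}_{LE}+\norm{\partial_x^I\nabla\Delta^{-1}\partial_0h'}_{\mathcal S}\la\delta .
\end{equation}
\end{proposition}

\begin{proof}
Local existence follows by taking $h-h(0)$ and $\partial h$ as unknowns. Let
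$$\mathcal E_s=\norm{\partial h'}_{H^s},\qquad m=\norm{h'}_{L^\infty}+\norm{\partial h'}_{L^\infty}.$$
The linear part of $D_0g_{0j}$ in \eqref{GaugeData} vanishes on the TT tensor $\tilde q$. So \eqref{Crit} gives $\mathcal E_s(0)\lesssim\delta+\e\lesssim\delta$. We argue by continuity, assuming $\norm{m}_{L^1\cap L^\infty}\le\e^{\sigma/2}$ on a time interval.

By \eqref{Huygens}, $\norm{\mathcal N(\e^{1/2}\ell)}_{H^s}\lesssim\e\ang{x^0}^{-1}$. The difference $\mathcal N(h)-\mathcal N(\e^{1/2}\ell)$ consists of $a^{\mu j}(h)\partial_\mu\partial_jh'$ and of the terms
\begin{equation}\label{hTerms}
  \partial h'\,\partial h',\qquad\e^{1/2}\partial\ell\,\partial h',\qquad\e^{1/2}\partial\ell\;h',\qquad\e^{1/2}\partial^2\ell\;h',
\end{equation}
multiplied by smooth functions of $(\e^{1/2}\ell,\e^{1/2}\partial\ell,h')$. We apply Moser's inequalities to $h'$, and always place $\ell$ and its derivatives in $L^\infty$. When no factor $h'$ carries a derivative, we use \eqref{Huygens} and Lemma \ref{Bilinear}(iii). This bounds the $H^s$ norms of the terms \eqref{hTerms} by $C(m+\Lambda)\mathcal E_s$. The commutators $[\partial_x^I,a^{\mu j}(h)]\partial_\mu\partial_jh'$, $|I|\le s$, have the same bound in $L^2$. The energy inequality for $\partial_0^2-\Delta-a^{\mu j}(h)\partial_\mu\partial_j$ now gives
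$$\mathcal E_s(x^0)\lesssim\delta+\e\log L+\int_0^{x^0}(m+\Lambda)\mathcal E_s,$$
so $\mathcal E_s\la\delta$ for every $s$.

Giving up one derivative, we also have
$$\norm{\mathcal N(h)}_{H^s}\lesssim\e\ang{x^0}^{-1}+(m+\Lambda)\mathcal E_{s+1}.$$
Hence $\norm{(\partial_0^2-\Delta)h'}_{L^1H^s}\la\delta$. Lemma \ref{Linear}, applied to $\partial_x^Ih'$, proves all the stated bounds that involve at most one time derivative. In particular $\norm{m}_{L^1\cap L^\infty}\la L^{1/2}\delta\lesssim\e^\sigma$, which closes the continuity argument.

Higher time derivatives are eliminated by \eqref{heq}. Inductively,
$$
  |\partial^I\partial h'|\lesssim\sum_{|I'|\le|I|}|\partial_x^{I'}\partial h'|+\mathbf 1_{\Sigma_{x^0}}\bigl(\e^{1/2}\ang{x^0}^{-1}|h'|+\e\ang{x^0}^{-2}\bigr).
$$
By Lemma \ref{Bilinear}(iii), the last term is $\la\delta$ in $\mathcal S$, $L^\infty L^2$ and $L^2L^2$, hence also in $LE$.
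\end{proof}

\subsection{An approximate proper time}

Let $\omega_r$ be defined like $\omega$ in \eqref{Phi}, but with the integral taken over $[0,r]$, and put
$$\Phi_\e=\Delta^{-1}\omega_L .$$
By \eqref{Huygens}, all spatial derivatives of $\omega_r$ and of $\omega-\omega_r$ are $O(\ang{x}^{-2})$. They are supported in $|x|\le r+r_0$ and in $|x|\ge r-r_0$, respectively. Consequently
\begin{equation}\label{PhiBounds}
  |\Phi_\e|\lesssim\log L,\qquad|\partial_x^I\nabla\Phi_\e|\lesssim1,\qquad|\partial_x^I\nabla\Delta^{-1}(\omega-\omega_r)|\lesssim\ang{r}^{-1}.
\end{equation}
Fix $0\le\chi\in C_c^\infty(0,1)$ with integral one, and let $\chi_1(r)=\int_0^r\chi$.

\begin{proposition}\label{TimeProp}
There is a function $f$, with $f\vert_{x^0=0}=0$ and $\partial f=\cO(\delta)$, such that the lapse of $\bar g$ relative to $t=x^0+f$ is
\begin{equation}\label{Nbar}
  \bar N=1+\e\chi(t)\Phi_\e+\bar n,\qquad|\partial^I\bar n|\la\e^3+\e^{3/2}\mathbf 1_{\{t\le2\}} .
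\end{equation}
If $\ell=0$, then $\Phi_\e=0$ and $|\partial^I\bar n|\la\e^3$.
\end{proposition}

\begin{proof}
For small $h$ and small $\xi\in\R^3$, let $\mathcal G(h,\xi)$ be the small number for which the covector $(1+\mathcal G,\xi)$ has square $-1$ with respect to $\eta+h$. Then $\mathcal G=-\frac12h_{00}+\mathcal G_2$, where $\mathcal G_2$ is a quadratic form in $(h_{0\mu},\xi)$ with coefficients smooth in $(h,\xi)$. Note that $h_{0\mu}=h'_{0\mu}=\cO(\delta)$. Define
$$
  f_0=-\int_0^{x^0}\bigl(\tfrac12h_{00}+\e\chi\Phi_\e\bigr),\qquad f_{n+1}=f_0+\int_0^{x^0}\mathcal G_2(h,\nabla f_n).
$$
We claim that
\begin{equation}\label{f0}
  \nabla f_0=\cO(\delta).
\end{equation}

Let us first finish the proof from this. If $u=\cO(A)$, $w=\cO(B)$ and $z$ is bounded with all its derivatives, then Cauchy-Schwarz in time gives $\int_0^{x^0}zuw=\cO(L^{1/2}AB)$. By induction,
$$\nabla f_n=\cO(\delta),\qquad f_{n+1}-f_n=\cO(\e^{(n+1)\sigma}\delta).$$
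Take $f=f_{n+1}$ for a fixed $n\ge3/\sigma$. Then
$$\partial_0f=\mathcal G(h,\nabla f)-d,\qquad d=\e\chi(x^0)\Phi_\e+\cO(\e^3).$$
In particular $\partial f=\cO(\delta)$, and so $|f|\la\e^\sigma$. By the definition of $\mathcal G$ we have $\bar N=1+d(1+z)$, where $z$ is a smooth function of $(h,\nabla f,d)$ vanishing at the origin. All derivatives of $z$ are $O(\e^{1/2})$. All derivatives of $\chi(t)-\chi(x^0)$ are $\la\delta$ and vanish for $t\ge2$. This proves \eqref{Nbar}.

It remains to prove \eqref{f0}. Since $\partial_0f_0=\cO(\delta)$, only spatial derivatives need attention. Integrate the $00$ component of \eqref{heq} in time. The initial value of $\partial_0h_{00}$ is zero; this is where maximality is used. We obtain
\begin{equation}\label{f0Formula}
  \nabla f_0=-\tfrac12\nabla\Delta^{-1}\partial_0h'_{00}+\e\nabla\Delta^{-1}\bigl(\omega_{x^0}-\chi_1(x^0)\omega_L\bigr)+\tfrac12\nabla\Delta^{-1}\int_0^{x^0}\mathcal N',
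\end{equation}
where $\mathcal N'=\mathcal N_{00}(h)-\frac\e2\sum_{j,k}(\partial_0\ell_{jk})^2$. The first term is covered by \eqref{hBounds}. The second term and its spatial derivatives are $O(\e\ang{x^0}^{-1})$ by \eqref{PhiBounds}, which suffices as $\e\le\delta$.

By \eqref{F00} and $\ell_{00}=0$, the expression $\mathcal N'$ is a sum of terms $h\,\partial^2h'$, $\partial h\,\partial h'$ and $\e h\,\partial\ell\,\partial\ell$, with coefficients smooth in $h$. Hence $|\partial_x^I\mathcal N'|\lesssim uw$, where
$$
  u=\sum_{|I'|\le|I|+1}|\partial^{I'}h|,\qquad w=\sum_{|I'|\le|I|+1}|\partial^{I'}\partial h'|+\e\ang{x^0}^{-2}\mathbf 1_{\Sigma_{x^0}} .
$$
The kernel of $\nabla\Delta^{-1}$ is $O(|x|^{-2})$. By Lemma \ref{Bilinear}(ii), Proposition \ref{hProp} and \eqref{Huygens}, the last term of \eqref{f0Formula} and its spatial derivatives are therefore $\la\e^{1/2}\delta$ pointwise. Their $\mathcal S$ norms are $\la L^{1/2}\e^{1/2}\delta\lesssim\delta$.
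\end{proof}

\subsection{Change of coordinates}

Since $f$ and $\partial f$ are uniformly small, $(x^0,x)\mapsto(t,x)$ is a diffeomorphism onto a region containing $[0,L]\times\R^3$, and it fixes the initial slice. From now on $\partial$, $\nabla$ and all norms refer to $(t,x)$. Thus $D_\mu=\partial_\mu+(D_\mu f)\partial_t$, with $\partial_0=\partial_t$. We keep the components $h_{\mu\nu}$, $g_{\mu\nu}$ from the old coordinates and treat them as scalars.

The change of variables fixes $x$ and has Jacobian close to one. So it preserves the $L^2_{t,x}$ and $LE$ norms up to constants. It also preserves the bounds $\cO(A)$: we have $|t-x^0|\le1$, and the supremum of $\norm{u}_{L^\infty}$ over a unit time interval is at most the integral of $\norm{u}_{L^\infty}+\norm{D_0u}_{L^\infty}$. Therefore $\sbb=(h,Dh,D^2h,Df,D^2f)$ satisfies
\begin{equation}\label{bBounds}
  \norm{\partial^I\sbb}_{L^\infty_{t,x}}\lesssim\e^{1/2},\qquad\norm{\partial^I\sbb}_{L^1L^\infty}\la\e^\sigma .
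\end{equation}
Moreover, after increasing $r_0$, each function $w=\partial_x^IDh$ or $w=\partial_x^ID^2h$ splits as $w=w_\ell+w'$, where
\begin{equation}\label{wBounds}
  |w_\ell|\lesssim\e^{1/2}\ang{t}^{-1}\mathbf 1_{\Sigma_t},\qquad\norm{w'}_{\mathcal S}+\norm{w'}_{LE}\la\delta,\qquad\norm{w'}_{L^2_{t,x}}\la\e^\sigma .
\end{equation}

\section{Main estimates}\label{Main}

We look for the solution of \eqref{Red} in the form
$$g_{\mu\nu}=\eta_{\mu\nu}+h_{\mu\nu}+\e^2H_{\mu\nu},\qquad(H,\partial_tH)\vert_{t=0}=0,$$
and write $\Theta=(\psi,\Psi_0,\dots,\Psi_3)$. The frame $e_a$ is a smooth function of $(g,Df)$, and its connection coefficients are linear in $(Dg,D^2f)$. After subtracting the equation for $\bar g$, we see that \eqref{Red} is a symmetric hyperbolic system for $(H,\partial H,\Theta)$ without inhomogeneous term. It has a smooth local solution, which solves \eqref{ED} by Lemma \ref{RedLemma}.

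Let $\scc$ denote any smooth function of $(\sbb,\e^2H)$, and $\sa$ any such function which vanishes at the origin. In schematic products we omit constant matrices and complex conjugates. By \eqref{Nbar} and Taylor's formula,
\begin{equation}\label{Lapse}
  N=1+\e\chi(t)\Phi_\e-\tfrac12\e^2H_{00}+\bar n+\e^2\sa H .
\end{equation}
Multiply \eqref{RedB} and \eqref{RedC} by $N\beta$. Since $\Gamma=0$ and the $e_j$ are tangent to the slices,
\begin{equation}\label{ThetaEq}
  \partial_t\Theta+(\alpha^j+\sa^j)\partial_j\Theta+i\e^{-1}N\beta\Theta=\sa\Theta+\e^2\scc\,\partial H\,\Theta+\e^3\scc\,\Theta^3,
\end{equation}
with Hermitian $\sa^j$.

Next insert \eqref{Psi0} in $T_{ab}$. The matrices $\alpha^j\beta$ are anti-Hermitian, so $T_{00}-\rho$, $T_{0j}$ and $T_{jk}$ are all sums of products $\psi\Psi_l$ with $l\in\{1,2,3\}$. Hence $\e^{-2}M_{ab}$ equals $\rho\delta_{ab}$ plus such products, and \eqref{RedA} becomes
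\begin{equation}\label{Heq}
  (\partial_t^2-\Delta-\sa^{\kappa j}\partial_\kappa\partial_j)H_{\mu\nu}=2\rho\,\delta_{\mu\nu}+\sum\nolimits_l\psi\Psi_l+\sa\Theta^2+\mathcal R .
\end{equation}
Here the $\sa^{\kappa j}$ are real scalars, and
\begin{equation}\label{Rdef}
  \mathcal R=\sa\,\partial H+\e^2\scc\,\partial H\,\partial H+\scc\,(Dh,D^2h)\,H .
\end{equation}

Fix an integer $s\ge5$ and set
$$E(t)=\norm{\Theta}_{H^s}+\norm{\partial H}_{H^{s-1}}+\e\norm{\partial H}_{H^s}.$$

\begin{proposition}\label{MainProp}
Let $C_1>0$, and suppose that the solution exists on $[0,L']$, $L'\le L$, with
\begin{equation}\label{Boot}
  E(t)\le\log(1/\e),\qquad\norm{\psi(t)}_{H^3}\le C_1 .
\end{equation}
Then for small $\e$, with constants that depend on $C_1$ but not on $L'$,
\begin{gather}
  E(t)\lesssim1,\qquad\norm{\tfrac12H_{00}+\Delta^{-1}\rho}_{L^2L^\infty}\la1,\label{MainA}\\
  \norm{\partial_t\psi+i\e^{-1}Q\psi+i\beta(\chi\Phi_\e+\e\Delta^{-1}\rho)\psi}_{L^1L^2}\la\e^\sigma .\label{MainB}
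\end{gather}
\end{proposition}

The proof takes up the rest of this section. Call a function of $t$ \emph{negligible} if its $L^1(0,L')$ norm is $\la\e^\sigma$, and denote such functions by $\mathfrak n(t)$. For example, the constant $\e^{3/2}$ is negligible. By \eqref{Boot}, $E\la1$, so powers of $E$ can be absorbed in $\mathfrak n$. From \eqref{bBounds} and $\norm{H}_{\Hul}\lesssim E$ we get
\begin{equation}\label{aBounds}
  \norm{\scc}_{\Hul}\lesssim1,\qquad\norm{\sa}_{\Hul}\lesssim\e^{1/2},\qquad\norm{\sa}_{\Hul}+\norm{\partial_t\sa}_{L^\infty}\le\mathfrak n .
\end{equation}

\subsection{Estimates for the density}

We have $\Psi_j=i\e(\partial_j+\sa\nabla+\sa+\e^2\scc\,\partial H)\psi$. Together with \eqref{Psi0} and \eqref{Boot}, this gives
\begin{equation}\label{PsiSmall}
  \norm{\Psi_j-i\e\partial_j\psi}_{H^{s-1}}\la\e^{3/2},\qquad\norm{\Theta}_{L^\infty}\lesssim\norm{\Theta}_{H^2}\lesssim1 .
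\end{equation}
By \eqref{Lapse}, \eqref{Nbar} and \eqref{aBounds}, the first component of \eqref{ThetaEq} reads
\begin{equation}\label{Flat}
  \partial_t\psi+i\e^{-1}Q\psi=\mathcal F:=-i\beta W\psi+\mathcal F',\qquad\norm{\mathcal F'}_{H^{s-1}}\le\mathfrak n,
\end{equation}
with the real potential $W=\chi\Phi_\e-\frac12\e H_{00}$.

The time derivative of $\rho$ is not small, so we replace $\rho$ by
$$\tilde\rho=\re\ang{Q\psi,\psi}=\rho-\e\re\ang{i\alpha^j\partial_j\psi,\psi}.$$
Since $Q^2=1-\e^2\Delta$,
$$\partial_t\tilde\rho=\e\re\ang{i\Delta\psi,\psi}+\re\ang{Q\mathcal F,\psi}+\re\ang{Q\psi,\mathcal F}.$$
The contribution of $\mathcal F'$ is negligible in $H^{s-2}\cap L^1$. The contribution of $-i\beta W\psi$ vanishes if $Q$ is replaced by $\beta$. What is left of it has norm $\lesssim\e E\norm{W\psi}_{H^{s-1}}\la\e\chi+\e^2$, which is negligible too. By Moser's inequality and \eqref{Boot},
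\begin{equation}\label{rhoBounds}
\begin{gathered}
  \norm{\partial_t\tilde\rho}_{H^{s-2}\cap L^1}\lesssim\e E+\mathfrak n,\qquad
  \norm{\tilde\rho}_{H^{s-2}\cap L^1}\lesssim\norm{\psi}_{H^s},\qquad\norm{\tilde\rho}_{H^2\cap L^1}\lesssim1,\\
  \norm{\rho-\tilde\rho}_{H^{s-1}\cap L^1}\lesssim\e E .
\end{gathered}
\end{equation}
Using also \eqref{PsiSmall}, we can write
\begin{equation}\label{Source}
  \text{r.h.s.}\eqref{Heq}=2\tilde\rho\,\delta_{\mu\nu}+Y+\mathcal R,\qquad\norm{Y}_{H^{s-1}}\lesssim\e E+\mathfrak n .
\end{equation}

\subsection{Estimates for the remainder}

Split $H$ into a slow and a fast part,
$$H=Z+H',\qquad Z_{\mu\nu}=-2\delta_{\mu\nu}\Delta^{-1}\tilde\rho,$$
and put $J=\norm{H'}_{L^2W^{1,\infty}}$, which is finite. We use the elliptic estimate $\norm{\nabla\Delta^{-1}n}_{H^m}\lesssim\norm{n}_{H^{m-1}\cap L^1}$. It gives $\norm{Z}_{W^{1,\infty}}\lesssim1$.

The first two terms of \eqref{Rdef} are negligible in the norm $\norm{\cdot}_{H^{s-1}}+\e\norm{\cdot}_{H^s}$, by \eqref{ul} and \eqref{aBounds}. We estimate the third term in $H^s$, discarding $\scc$ by \eqref{ul}. If a derivative falls on $H$, the result is negligible by \eqref{bBounds}. There remain the products $wH$, with $w=w_\ell+w'$ as in \eqref{wBounds}. For these,
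\begin{align*}
  \norm{w_\ell H}_{L^2}&\lesssim\Lambda E,\\
  \norm{w'Z}_{L^1L^2}&\le L^{1/2}\norm{w'Z}_{L^2_{t,x}}\la L^{1/2}\delta\lesssim\e^\sigma,\\
  \norm{w'H'}_{L^1L^2}&\le\norm{w'}_{L^2_{t,x}}\norm{H'}_{L^2L^\infty}\la\e^\sigma J .
\end{align*}
The first line is Lemma \ref{Bilinear}(iii). The second follows from Lemma \ref{Bilinear}(i), since $\norm{\partial_t\tilde\rho}_{L^1_{t,x}}\la1$ by \eqref{rhoBounds}.

To bound $J$, note that \eqref{Heq} and \eqref{Source} give
$$\partial_tH'=\partial_tH-\partial_tZ,\qquad\partial_t(\partial_tH)=\Delta H'+\sa\nabla\partial H+Y+\mathcal R .$$
The terms $\nabla\partial_tZ$, $\sa\nabla\partial H$ and $Y$ are $\la1$ in $L^1H^2$, and $\norm{\nabla H'(0)}_{H^2}\lesssim1$. Lemma \ref{Linear}, applied to $H'$ and $\nabla H'$, yields $J\la1+\e^\sigma J$. Hence $J\la1$, and we conclude that
\begin{equation}\label{RBound}
  \norm{\mathcal R}_{H^{s-1}}+\e\norm{\mathcal R}_{H^s}\lesssim\Lambda E+\mathfrak n,\qquad\e\norm{H'}_{W^{1,\infty}}\le\mathfrak n .
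\end{equation}

Since $\frac12H_{00}+\Delta^{-1}\rho=\frac12H'_{00}+\Delta^{-1}(\rho-\tilde\rho)$, we obtain the second bound in \eqref{MainA}. Inserting it in \eqref{Flat} gives \eqref{MainB}, because $\e L^{1/2}\lesssim\e^\sigma$.

\subsection{Energy estimates}

Apply $\partial_x^I$, $|I|\le s$, to \eqref{ThetaEq} and take the real part of the $L^2$ product with $\partial_x^I\Theta$. The matrix $iN\beta$ is anti-Hermitian, so the singular term enters only through $\e^{-1}[\partial_x^I,N]\Theta$. All terms containing $\sa$, $\bar n$ or $\e^3$ are negligible, by \eqref{ul}, \eqref{aBounds} and \eqref{Nbar}. For the remaining ones we use Moser's inequalities, \eqref{PhiBounds}, \eqref{PsiSmall} and \eqref{RBound}:
\begin{align*}
  \chi\norm{[\partial_x^I,\Phi_\e]\Theta}_{L^2}&\lesssim\chi E,\\
  \e\norm{[\partial_x^I,H_{00}]\Theta}_{L^2}&\lesssim\e\norm{\nabla H}_{L^\infty}E+\e\norm{\nabla H}_{H^{s-1}}\norm{\Theta}_{L^\infty}\lesssim\e E+\mathfrak n,\\
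  \e^2\norm{\scc\,\partial H\,\Theta}_{H^s}&\lesssim\e^2\norm{\partial H}_{H^s}\norm{\Theta}_{L^\infty}+\e^2E^2\lesssim\e E+\mathfrak n .
\end{align*}
As $\norm{\Theta(0)}_{H^s}\lesssim\norm{\psi_0}_{H^{s+1}}\lesssim1$, it follows that
\begin{equation}\label{E1}
  \norm{\Theta(t)}_{H^s}\lesssim1+\int_0^t(\e+\chi)E .
\end{equation}

We apply Lemma \ref{Energy} to \eqref{Heq} twice. With $m=s-1$ and $n=2\tilde\rho\,\delta_{\mu\nu}$, the bounds \eqref{rhoBounds}, \eqref{Source} and \eqref{RBound} give
\begin{equation}\label{E2}
  \norm{\partial H(t)}_{H^{s-1}}\lesssim1+\sup_{[0,t]}\norm{\Theta}_{H^s}+\int_0^t(\e+\Lambda)E .
\end{equation}
With $m=s$ and $n=0$, we only use that the r.h.s.\ of \eqref{Heq} has the form $\scc\,\Theta^2+\mathcal R$, where $\norm{\scc\,\Theta^2}_{H^s}\lesssim E$. Thus
\begin{equation}\label{E3}
  \e\norm{\partial H(t)}_{H^s}\lesssim1+\int_0^t(\e+\Lambda)E .
\end{equation}
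Combining \eqref{E1}--\eqref{E3}, we get $E(t)\lesssim1+\int_0^t(\e+\chi+\Lambda)E$. The integral of $\e+\chi+\Lambda$ over $[0,L]$ is $O(1)$, so $E\lesssim1$ by Gronwall's inequality. Proposition \ref{MainProp} is proved.

\section{Long time existence and the Newtonian limit}\label{Limit}

Let $v^\e$ solve \eqref{SN} with datum $e^{-i\beta\Phi_\e}\psi_0$, and put
$$\tilde v(t)=e^{i\beta(1-\chi_1(t))\Phi_\e}v^\e(\e t).$$
Thus $\tilde v(0)=\psi_0$, and $\tilde v(t)=v^\e(\e t)$ for $t\ge1$. By \eqref{PhiBounds} and Lemma \ref{SNLemma}, $\tilde v$ is bounded in every $H^s$ on $[0,L]$, uniformly for small $\e$. We fix $C_1$ so that $\norm{\tilde v(t)}_{H^3}\le C_1-1$.

\begin{lemma}\label{Compare}
Under \eqref{Boot}, the function $u=e^{i\beta t/\e}\psi$ satisfies
$$\norm{u-\tilde v}_{L^\infty H^k}\la\e^{\sigma(1-k/s)}\qquad\text{for }0\le k\le s .$$
\end{lemma}

\begin{proof}
By \eqref{MainA} and interpolation, it suffices to take $k=0$. Write $\approx$ for equality up to an error that is $\la\e^\sigma$ in $L^\infty L^2$. Note that $\Delta^{-1}\rho=U[u]$, and that $(\chi\Phi_\e+\e U[u])\psi$ is $\la1$ in $L^1H^4$. Duhamel's formula, \eqref{MainB} and \eqref{Propagator} give
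\begin{equation}\label{Duhamel}
  u(t)\approx V(\e t)\psi_0-i\beta\int_0^tV(\e(t-t'))\bigl(\chi\Phi_\e+\e U[u]\bigr)u(t')\,dt' .
\end{equation}

For $t\le1$ we have $V(\e t)-I=O(\e)$ from $H^2$ to $L^2$. Hence
$$u(t)=\psi_0-i\beta\int_0^t\chi\Phi_\e u\,dt'+r(t),\qquad r\approx0 .$$
So $u-r$ solves $(\partial_t+i\beta\chi\Phi_\e)(u-r)=-i\beta\chi\Phi_\e r$. The integrating factor is unitary and $|\Phi_\e|\la1$. Therefore $u\approx e^{-i\beta\chi_1\Phi_\e}\psi_0\approx\tilde v$ for $t\le1$.

For $t\ge1$, we insert this in the term of \eqref{Duhamel} containing $\chi$, and find
$$u(t)\approx V(\e t)e^{-i\beta\Phi_\e}\psi_0-i\e\beta\int_0^tV(\e(t-t'))U[u]u(t')\,dt' .$$
The function $v^\e(\e t)$ satisfies this equation exactly. We subtract the two equations. The range $t'\le1$ contributes $O(\e)$, and \eqref{L2Lip} and Gronwall's inequality give $u\approx\tilde v$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{Thm1} and \ref{Thm2}]
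For small $\e$, both inequalities in \eqref{Boot} are strict at $t=0$. On any interval $[0,L']$ where they hold, Proposition \ref{MainProp} gives $E\lesssim1$, and Lemma \ref{Compare} gives $\norm{\psi}_{H^3}\le C_1-\frac12$. So they remain strict. Moreover $\norm{H}_{L^2}\le\norm{\partial_tH}_{L^1L^2}$ stays finite and $|\e^2H|\lesssim\e^2$, so the continuation criterion applies. The solution therefore exists on $[0,L]$ and satisfies \eqref{Boot} there. It does not depend on the choice of $s$. Part (i) of Theorem \ref{Thm1} follows from \eqref{bBounds}, under either hypothesis.

Suppose $\ell=0$. Then $\Phi_\e=0$ and $\tilde v(t)=v^\e(\e t)$. Part (ii) follows from Lemma \ref{Compare} with $s$ large, and from the Lipschitz bound in Lemma \ref{SNLemma}. By \eqref{Lapse},
$$\e^{-2}(N-1)-U[u]=-\bigl(\tfrac12H_{00}+\Delta^{-1}\rho\bigr)+\e^{-2}\bar n+\sa H .$$
Since $d\tau=\e\,dt$, the bounds \eqref{MainA}, \eqref{aBounds} and $|\bar n|\la\e^3$ show that this is $\la\e^{1/2}$ in $L^2_\tau L^\infty_x$. Also $U[u]-U[v]\to0$ uniformly, by (ii) and Hardy's inequality. This proves (iii).

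For general $\ell$, put $\theta_\e=\Phi_\e(0)$. By \eqref{PhiBounds}, $\theta_\e=O(\log\frac1\e)$ and $|\nabla(\Phi_\e-\Phi)|\lesssim\e$. Thus $\Phi_\e-\theta_\e\to\Phi$ pointwise. By dominated convergence,
$$e^{i\beta\theta_\e}v^\e(0)\longrightarrow e^{-i\beta\Phi}v_0$$
in $L^2$, and then in every $H^k$ by interpolation. Multiplication by the constant matrix $e^{i\beta\theta_\e}$ preserves \eqref{SN}. Theorem \ref{Thm2} now follows from Lemmas \ref{SNLemma} and \ref{Compare}.
\end{proof}

\section{Proofs of the estimates in Section \ref{Spacetime}}\label{SpacetimeProofs}

\begin{proof}[Proof of Lemma \ref{Linear}]
Riesz transforms commute with the flow and are bounded on $L^2$. By Duhamel's formula and Minkowski's inequality, it therefore suffices to show
$$\norm{e^{\pm it|\nabla|}\phi}_{\mathcal S}\la\norm{\nabla\phi}_{H^1},\qquad\norm{e^{\pm it|\nabla|}\phi}_{LE}\lesssim\norm{\phi}_{L^2}.$$
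Let $\phi_\lambda$ be the part of $\phi$ at dyadic frequency $\lambda$. For $2<p\le\infty$, the Strichartz \cite{KT} and Bernstein inequalities give
$$\norm{e^{\pm it|\nabla|}\phi_\lambda}_{L^pL^\infty}\le C_p\lambda^{3/2-1/p}\norm{\phi_\lambda}_{L^2}.$$
The exponent lies strictly between $1$ and $2$, so the sum over $\lambda$ is at most $C_p\norm{\nabla\phi}_{H^1}$. The first estimate follows by taking $p=\infty$, and by taking $p$ close to $2$ and using H\"older's inequality in time.

For the second, split $\widehat\phi$ into six pieces, on each of which some $\xi_j$ has a fixed sign and $|\xi_j|\ge|\xi|/2$. There the substitution $\xi_j\mapsto|\xi|$ has Jacobian comparable to one. By Plancherel's theorem, the $L^2$ norm of the corresponding wave on each hyperplane $x_j=\text{const}$ of $\R^{1+3}$ is $\lesssim\norm{\phi}_{L^2}$. Now integrate in $x_j$ over an interval of length $2r$.
\end{proof}

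\begin{proof}[Proof of Lemma \ref{Bilinear}]
(i) Let $n^*(y)=\sup_t|n(t,y)|$. Then $\norm{n^*}_{L^1}\le\norm{n(0)}_{L^1}+\norm{\partial_tn}_{L^1_{t,x}}$, and Minkowski's inequality gives
$$\norm{w\Delta^{-1}n}_{L^2_{t,x}}\le\int n^*(y)\,\bigl\Vert|x-y|^{-1}w\bigr\Vert_{L^2_{t,x}}\,dy .$$
In the inner norm, the region $|x-y|\le1$ contributes $\lesssim\norm{w}_{L^2L^\infty}$. A dyadic shell $|x-y|\sim r\ge1$ contributes $\lesssim r^{-1/2}\norm{w}_{LE}$, which is summable.

(ii) The region $|x-y|\le1$ contributes $\lesssim\norm{u}_{\mathcal S}\norm{w}_{\mathcal S}$. A dyadic shell of radius $1\le r\le L$ contributes
$$\lesssim r^{-2}\cdot r^{3/2}\norm{u}_{L^2L^\infty}\cdot r^{1/2}\norm{w}_{LE},$$
and there are $O(\log L)$ such shells. A shell of radius $r>L$ contributes
$$\lesssim r^{-2}L\cdot r\norm{u}_{L^\infty L^6}\norm{w}_{L^\infty L^2},$$
and the factors $L/r$ have bounded sum.

(iii) For $|y|=1$, Cauchy-Schwarz gives $|u(ry)|^2\le r^{-1}\int_r^\infty|\nabla u(r'y)|^2r'^2\,dr'$. Hence $\int_{|x|=r}|u|^2\le r\norm{\nabla u}_{L^2}^2$. Integrate over $|r-t|\le r_0$.
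\end{proof}

\begin{proof}[Proof of Lemma \ref{Energy}]
For $|I|\le m$ put $u_I=\partial_x^Iu$ and $n_I=\partial_x^In$. Consider the energy
$$\frac12\int|\partial_tu_I|^2+(\delta^{jk}+a^{jk})\partial_ju_I\,\partial_ku_I\,dx\sim\norm{\partial u_I}_{L^2}^2 .$$
By \eqref{ul}, its time derivative is at most
$$C\bigl(\norm{a}_{\Hul}+\norm{\partial_ta}_{L^\infty}\bigr)\norm{\partial u}_{H^m}^2+\norm{Y}_{H^m}\norm{\partial u}_{H^m}+\int n_I\,\partial_tu_I\,dx .$$
The integral of the last term over $[0,t]$ equals
$$\int n_Iu_I(t)\,dx-\int_0^t\!\!\int\partial_tn_I\,u_I\,dx\,dt' .$$
Now
$$\Bigl|\int n_Iu_I\,dx\Bigr|\le\norm{\nabla\Delta^{-1}n_I}_{L^2}\norm{\nabla u_I}_{L^2}\lesssim\norm{n}_{H^{m-1}\cap L^1}\norm{\partial u}_{H^m},$$
and the same holds with $\partial_tn$ in place of $n$. Sum over $I$, take the supremum in $t$, and absorb the terms containing $a$.
\end{proof}

\section{Proof of Proposition \ref{DataProp}}\label{DataSection}

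Fix $s\ge3$. We seek a function $u$ and a vector field $X$ in the space $\mathcal X^s=\{u\in L^6:\nabla u\in H^s\}$, and set
$$
  q=(1+u)q_E+p,\qquad K=K'-\tfrac13(\tr_qK')\,q,
$$
where
$$K'_{jk}=P_{jk}+\partial_jX_k+\partial_kX_j-\tfrac23\delta_{jk}\dv X .$$
Then $\tr_qK=0$, and $\tr_qK'=(q^{jk}-\delta^{jk})K'_{jk}$ is quadratic. Since $p$ and $P$ are TT, the linear parts of $R(q)$ and $\dv_qK$ are $-2\Delta u$ and $\Delta X+\frac13\nabla\dv X$. We write the remaining top order terms in divergence form. Then \eqref{Constraints} becomes
\begin{equation}\label{Elliptic}
  \Delta u=\dv A_1+B_1+\e^2G_1,\qquad\Delta X+\tfrac13\nabla\dv X=\dv A_2+B_2+\e^2G_2 .
\end{equation}
All coefficients are smooth functions of $q$, and:
\begin{itemize}
\item the $A_i$ are linear in $(\nabla q,K')$, with coefficients vanishing at $q=q_E$;
\item the $B_i$ are quadratic in $(\nabla q,K')$;
\item the $G_i$ are quadratic in $(\psi_0,\nabla\psi_0)$ and affine in $(\nabla q,K')$, because $\Omega_j$ is linear in $(\nabla q,K)$.
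\end{itemize}

Both operators on the left of \eqref{Elliptic} are elliptic with constant coefficients. By Plancherel's theorem, their inverses map $\dv H^s+(H^s\cap L^1)$ boundedly into $\mathcal X^s$. Let $d=\norm{(p,P)}_s+\norm{(u,X)}_{\mathcal X^s}$ be small. By \eqref{ul},
$$\norm{A_i}_{H^s}+\norm{B_i}_{H^s\cap L^1}\lesssim d^2,\qquad\norm{G_i}_{H^s\cap L^1}\lesssim1 .$$
The corresponding Lipschitz constants in $(u,X)$ are $O(d)$ and $O(1)$. For small $\e$, \eqref{Elliptic} therefore defines a contraction on a ball of radius $C(\norm{(p,P)}_s^2+\e^2)$ in $\mathcal X^s$. Its fixed point is unique in a small ball whose radius does not depend on $\e$.

Take the solution given by $s=3$. It solves an elliptic system whose top order coefficients depend only on $q$ and are uniformly close to constants. By the usual difference quotient argument it lies in every $\mathcal X^s$. For each $s$ and all small $\e$ it coincides, by uniqueness, with the fixed point found in $\mathcal X^s$. This gives the stated bounds. \qed

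\end{document}
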